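\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\TE}{T_{\mathrm{Exact}}}
\newcommand{\hI}{\widehat{I}}
\allowdisplaybreaks

\begin{document}
\title{On Exact Synthesis of Quantum Channels:\\ A Zero-Error Quantum Reverse Shannon Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
With unlimited shared randomness, a classical channel can be synthesized exactly by a variable-length code whose rate is the channel capacity. With unlimited entanglement, the quantum reverse Shannon theorem synthesizes a quantum channel at its entanglement-assisted capacity, but only approximately. In this paper, we determine the rate of exact synthesis for every finite-dimensional quantum channel. We first show that the minimum expected message length for one use of a channel is its Belavkin--Staszewski mutual information, up to a term that is doubly logarithmic in the dimension. This quantity is not additive. Nevertheless, we evaluate its regularization by complex interpolation. The result is an additive single-letter formula for the exact synthesis rate, for both memoryless and worst-case inputs, with an exponential strong converse. For a full-rank input, the rate equals the quantum mutual information if and only if the joint reference--output state commutes with the product of its marginals. Thus, unlike in the classical case, exactness has a price even when the shared resource is unlimited. For amplitude damping channels we obtain the rate in closed form, and its ratio to the entanglement-assisted capacity is unbounded.
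\end{abstract}

\section{Introduction}

Does it cost more to reproduce a correlation perfectly than to reproduce it almost perfectly? Wyner \cite{Wyner} found the rate of common randomness with which two terminals can approximately generate a pair of correlated sources. Kumar, Li, and El Gamal (KLE) \cite{KLE} required exact generation, allowed variable-length codes, and asked whether the rate changes. Yu and Tan \cite{YuTan} proved that it does, already for doubly symmetric binary sources, and gave a single-letter upper bound for general sources. They also studied the exact synthesis of a channel with a limited amount of shared randomness \cite{YuTanECS}. Recently, Yu proved that these bounds are tight for Gaussian sources \cite{YuGauss} and for all finite-alphabet sources \cite{YuDiscrete}.

In the classical theory, the price of exactness disappears when shared randomness is free. Bennett, Shor, Smolin, and Thapliyal \cite{BSST} showed that a channel can then be synthesized exactly, at an expected rate equal to its capacity. Harsha, Jain, McAllester, and Radhakrishnan \cite{HJMR} proved a one-shot version, later sharpened by Li and El Gamal \cite{SFRL}: the minimum expected message length is the mutual information, up to a logarithmic term.

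The quantum counterpart is the quantum reverse Shannon theorem \cite{QRST,BCR}. It states that, with free entanglement, a quantum channel $\cN$ can be synthesized from classical communication at the rate of its entanglement-assisted capacity $C_{\mathrm E}(\cN)$. Here the synthesis is only asymptotically faithful. KLE's question therefore arises again: can the error be removed at no cost in rate, and if not, what is the cost?

Exact codes are known in special cases. These include Bell-diagonal channels, which reduce to classical channels by teleportation \cite{BSST99,BSST}, and the remote preparation of pure states \cite{RSP}. Duan and Winter \cite{DuanWinter} solved the fixed-length problem when entanglement is replaced with arbitrary no-signalling correlations; the rate is then the max-information of the channel (see also \cite{FWTB}). On the negative side, Anshu, Garg, Harrow, and Yao \cite{AGHY} showed that the one-shot expected cost of sending a state from an ensemble can be far above the von Neumann entropy. Hence the direct quantum translation of \cite{HJMR} is false. To our knowledge, neither its correct replacement nor the exact synthesis rate of a general channel was known. In this paper, we determine both. Table~\ref{tab} compares the rates.

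\begin{table}[h]
\centering
\caption{Synthesis Rates for Worst-Case Inputs with an Unlimited Shared Resource.}
\label{tab}
\begin{tabular}{|c|c|c|c|c|}
\hline
Channel & Resource & Length & Accuracy & Rate\\
\hline\hline
Classical & Randomness & Variable & Exact & Shannon capacity \cite{BSST}\\
Quantum & Entanglement & Fixed & Approximate & $C_{\mathrm E}(\cN)$ \cite{QRST,BCR}\\
Quantum & No-signalling & Fixed & Exact & Max-information \cite{DuanWinter}\\
Quantum & Entanglement & Variable & Exact & $\max_\rho\Gamma(\cN,\rho)$ (Theorem~\ref{thm:single})\\
\hline
\end{tabular}
\end{table}

\subsection{Main Contributions}

\begin{itemize}
\item We prove a quantum version of the one-shot theorem of \cite{HJMR}. The minimum expected length is the Belavkin--Staszewski (BS) mutual information, up to $O(\log\log d)$ bits in dimension $d$ (Theorem~\ref{thm:oneshot}).
\item We give a single-letter characterization of the exact synthesis rate of every channel, with a strong converse (Theorem~\ref{thm:single}). This is possible although the BS mutual information is not additive (Proposition~\ref{prop:deph}).
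\item For full-rank inputs, we give a necessary and sufficient condition for the exact and approximate rates to agree (Theorem~\ref{thm:equality}). We evaluate the rate for amplitude damping channels and pure-state ensembles.
\item The code is a quantum form of the mixture decomposition used in \cite{KLE,YuTan}. It combines Matsumoto's reverse test \cite{Matsumoto}, the flattening idea of Anshu and Jain \cite{AnshuJain}, and the use of random unitaries with a teleportation fallback from \cite{RSP}. To keep it exact, we prove a stopping-time version of embezzlement \cite{vDH,LTW} (Lemma~\ref{lem:erase}). The single-letterization identifies the regularized quantity with the derivative of a complex interpolation norm (Lemmas~\ref{lem:tensor} and~\ref{lem:gap}).
\end{itemize}

\subsection{Notations}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. The operator norm is $\|\cdot\|$, and $\|\cdot\|_2$ is the norm of the inner product $\langle X,Y\rangle=\tr X^\dagger Y$. Identity tensor factors are often omitted. Powers of a positive semidefinite operator are taken on its support.

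Let $\cN$ be a channel from $A$ to $B$, of finite dimensions $d_A$ and $d_B$, and let $d:=\max\{d_A,d_B,2\}$. By shrinking $B$, we assume $\cN(I)>0$. Let $R$ be a copy of $A$. The Choi operator of $\cN$ is
\[
J:=\sum_{a,a'}|a\rangle\langle a'|_R\otimes\cN(|a\rangle\langle a'|),\qquad \tr_BJ=I_R,
\]
and $E\subseteq R\otimes B$ denotes its support. For a state $\rho$ on $A$, an operator $\sigma>0$ on $B$, and an operator $Y$ on $E$, define
\begin{equation}
\rho_E:=J^{1/2}(\rho^{\top}\otimes I)J^{1/2},\qquad
L_\sigma:=J^{1/2}(I\otimes\sigma^{-1})J^{1/2},\qquad
\cM(Y):=\tr_R\big[J^{1/2}YJ^{1/2}\big].
\end{equation}
The first two are regarded as operators on $E$. Then $L_\sigma>0$, and $\rho_E$ is a state (up to a transpose, the state of the environment). We also put
\[
\xi=\xi_{RB}:=(\rho^\top)^{1/2}J(\rho^\top)^{1/2}.
\]
This is the state obtained by sending half of a purification of $\rho$ through $\cN$. With $D(\xi\|S):=\tr\xi(\log\xi-\log S)$, the mutual information and the entanglement-assisted capacity are
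\[
I(\cN,\rho):=D(\xi\|\xi_R\otimes\xi_B),\qquad C_{\mathrm E}(\cN):=\max_\rho I(\cN,\rho).
\]

\section{Problem Formulations}

\subsection{Exact Synthesis of a Quantum Channel}

A sender holds the input system $A$, which may be entangled with a reference. A receiver must produce the output system $B$.

\begin{defn}
A \emph{variable-length code} consists of countably many finite-dimensional bipartite states shared in advance, an encoder, and a decoder. The encoder applies an adaptive sequence of instruments to $A$ and to the sender's shares, each acting on finitely many systems. It then sends a binary word $m$, of length $\ell_m$, from a prefix-free set. Given $m$, the decoder acts in the same way on the receiver's shares and outputs $B$. On every input, both stop with probability one.
\end{defn}

Let $\cN_m$ be the completely positive map from $A$ to $B$ that describes the runs with message $m$. The code is \emph{exact} if $\sum_m\cN_m=\cN$. This is an equality of channels, so it holds on all inputs. An input state $\rho$ enters only through the expected length $\mathbb E_\rho[\ell]:=\sum_m\ell_m\tr\cN_m(\rho)$.

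\begin{defn}
Let $\ell^*(\cN,\rho)$ be the infimum of $\mathbb E_\rho[\ell]$ over exact codes for $\cN$, and let $\ell^*(\cN)$ be the infimum of $\sup_\rho\mathbb E_\rho[\ell]$. The \emph{exact synthesis rates} for memoryless and for worst-case inputs are
\[
\TE(\cN,\rho):=\lim_{n\to\infty}\frac1n\ell^*(\cN^{\otimes n},\rho^{\otimes n}),\qquad
\TE(\cN):=\lim_{n\to\infty}\frac1n\ell^*(\cN^{\otimes n}).
\]
\end{defn}

The limits exist because expected lengths add when codes are run in parallel. In the second rate, the input may be entangled across the $n$ uses. The corresponding rates for approximate synthesis are $I(\cN,\rho)$ and $C_{\mathrm E}(\cN)$ \cite{QRST,BCR}.

\subsection{Belavkin--Staszewski Mutual Information}

Define
\begin{equation}
\hI(\cN,\rho):=\inf_{\sigma>0,\ \tr\sigma=1}\tr[\rho_E\log L_\sigma].\label{eq:BS}
\end{equation}
For $\rho>0$, the polar decomposition gives
\begin{equation}
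\xi_R^{1/2}J^{1/2}=\xi^{1/2}U,\qquad \rho_E=U^\dagger\xi U,\label{eq:polar}
\end{equation}
where $U$ maps $E$ unitarily onto the support of $\xi$. Hence
\begin{equation}
\tr[\rho_E\log L_\sigma]=\tr\big[\xi\log\big(\xi^{1/2}(\xi_R\otimes\sigma)^{-1}\xi^{1/2}\big)\big],\label{eq:BS2}
\end{equation}
which is the BS relative entropy \cite{BS} of $\xi$ with respect to $\xi_R\otimes\sigma$. Its expression through the Choi operator, which is linear in $\rho$, appears in \cite{FangFawzi}. For $\rho>0$ the infimum in \eqref{eq:BS} is attained. Indeed, $\rho_E>0$, $L_\sigma\ge J$, and $\tr L_\sigma=\tr[\sigma^{-1}\cN(I)]$ diverges as $\sigma$ becomes singular.

\section{Main Results}

\subsection{One-Shot and Multi-letter Characterizations}

The first result holds for a single use of the channel. It is proved in Appendix~\ref{app:oneshot}.

\begin{thm}[One-Shot Bounds]\label{thm:oneshot}
There is an absolute constant $C_0$ such that, for all $\cN$ and $\rho$,
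\begin{equation}
\hI(\cN,\rho)\le\ell^*(\cN,\rho)\le\hI(\cN,\rho)+5\log\log d+C_0.
\end{equation}
Moreover, for each state $\sigma>0$, there is one exact code that satisfies
\begin{equation}
\mathbb E_\rho[\ell]\le\tr[\rho_E\log L_\sigma]+5\log\log d+C_0\quad\text{for all }\rho.\label{eq:ach}
\end{equation}
\end{thm}

For $n$ uses the overhead is $O(\log n)$. Consequently,
\begin{equation}
\TE(\cN,\rho)=\lim_{n\to\infty}\frac1n\hI(\cN^{\otimes n},\rho^{\otimes n}).\label{eq:multi}
\end{equation}

\subsection{Single-letter Characterization}

Let $\cF$ be the class of bounded continuous functions from the strip $\{z\in\mathbb C:0\le\re z\le1\}$ to the operators on $E$ that are analytic in its interior. Call $f\in\cF$ \emph{admissible} for $\rho$ if
\[
\|f(it)\|_2\le1\ \text{ for all }t\in\mathbb R,\qquad\text{and}\qquad f(\theta)=\sqrt{\rho_E}\ \text{ for some }\theta\in(0,1).
\]
For $Y\ge0$, let $H_{1/2}(Y):=2\log\tr\sqrt Y$. On states, this is the R\'enyi entropy of order $1/2$. Define
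\begin{equation}
\Gamma(\cN,\rho):=\inf_{f\text{ admissible}}\ \sup_{t\in\mathbb R}\ H_{1/2}\Big(\cM\big(f(1+it)f(1+it)^\dagger\big)\Big).\label{eq:Gamma}
\end{equation}
This expression involves one copy of the channel. The function $f$ plays the part of an auxiliary random variable. The following theorem is our main result, and is proved in Appendix~\ref{app:single}.

\begin{thm}[Exact Quantum Reverse Shannon Theorem]\label{thm:single}
For every channel $\cN$ and every input state $\rho$,
\begin{equation}
\TE(\cN,\rho)=\Gamma(\cN,\rho),\qquad\TE(\cN)=\max_\rho\Gamma(\cN,\rho).
\end{equation}
In addition, the following hold, with $\Gamma=\Gamma(\cN,\rho)$.
\begin{enumerate}
\item Redundancy: $n\Gamma\le\ell^*(\cN^{\otimes n},\rho^{\otimes n})\le n\Gamma+O(\log n)$.
\item Strong converse: for each $r<\Gamma$ there is $\delta>0$ such that every exact code for $\cN^{\otimes n}$ satisfies $\mathbb P(\ell\le nr)\le2^{-n\delta}$ on the input $\rho^{\otimes n}$.
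\item Additivity: $\Gamma(\cN_1\otimes\cN_2,\rho_1\otimes\rho_2)=\Gamma(\cN_1,\rho_1)+\Gamma(\cN_2,\rho_2)$, and $\TE(\cN_1\otimes\cN_2)=\TE(\cN_1)+\TE(\cN_2)$.
\end{enumerate}
\end{thm}

\begin{rem}
For fixed $\theta$, \eqref{eq:Gamma} is the logarithm of a convex program. The program is infinite-dimensional, but $\Gamma$ can be computed to any prescribed accuracy. Let $\omega_n:=\int\sigma^{\otimes n}\,\mathrm d\sigma$, where $\mathrm d\sigma$ is the Hilbert--Schmidt probability measure on the states of $B$. The proof shows that
\begin{equation}
n\Gamma\le\hI(\cN^{\otimes n},\rho^{\otimes n})\le\tr[\rho_E^{\otimes n}\log L_{\omega_n}]\le n\Gamma+d^2\log(n+1).\label{eq:sandwich}
\end{equation}
\end{rem}

The formula \eqref{eq:Gamma} can be read as follows. Since $H_{1/2}(Y)=\inf_\sigma\log\tr[\sigma^{-1}Y]$, it selects a reference state $\sigma$ separately at each point of the right edge of the strip. In contrast, \eqref{eq:BS} must commit to one $\sigma$. A block code has the larger freedom because $\omega_n$ dominates all states $\sigma^{\otimes n}$ at once, up to a polynomial factor. Theorem~\ref{thm:single} says that block coding gains nothing more.

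\subsection{Condition for Equality of Exact and Approximate Rates}

The next theorem and its corollary are proved in Appendix~\ref{app:equality}.

\begin{thm}\label{thm:equality}
For $\rho>0$, we have $\TE(\cN,\rho)\ge I(\cN,\rho)$, with equality if and only if
\begin{equation}
[\xi_{RB},\ \xi_R\otimes\xi_B]=0.\label{eq:commute}
\end{equation}
\end{thm}

\begin{cor}\label{cor:cap}
Suppose that $C_{\mathrm E}(\cN)$ is attained by a state $\rho>0$. Then $\TE(\cN)=C_{\mathrm E}(\cN)$ if and only if \eqref{eq:commute} holds for this state.
\end{cor}

Condition \eqref{eq:commute} holds for classical channels with classical inputs, in agreement with \cite{BSST,HJMR}. It also holds whenever the input and the output are both maximally mixed. Thus the quantum reverse Shannon theorem can be made exact at no cost for every unital channel whose optimal input is maximally mixed.

The gap in the other cases resembles the type overflow identified in \cite{YuTan}. An approximate code can be completed to an exact one by a rare correction only if its output is \emph{dominated} by a small multiple of the target. Restricting a distribution to a typical set preserves domination. Projecting $\xi^{\otimes n}$ onto a typical subspace of $(\xi_R\otimes\xi_B)^{\otimes n}$ need not do so, because it can move weight into directions in which $\xi^{\otimes n}$ is exponentially small. Approximate synthesis can ignore this weight, whereas exact synthesis cannot.

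\subsection{Amplitude Damping, Pure-State, and Dephasing Channels}

In many cases, $\Gamma$ reduces to a finite-dimensional expression. The two propositions below are proved in Appendix~\ref{app:examples}.

\begin{prop}\label{prop:closed}
Suppose that a state $\sigma>0$ satisfies $[L_\sigma,\rho_E]=0$ and $\cM(\rho_EL_\sigma^{-1})=\sigma^2$. Then
\[
\Gamma(\cN,\rho)=\hI(\cN,\rho)=\tr[\rho_E\log L_\sigma].
\]
The second hypothesis follows from the first if $\sigma$ attains the infimum in \eqref{eq:BS}.
\end{prop}

The amplitude damping channel $\mathcal A_\eta$ with transmissivity $\eta\in(0,1)$ has Kraus operators $K_0=\diag(1,\sqrt\eta)$ and $K_1=\sqrt{1-\eta}\,|0\rangle\langle1|$.

\begin{cor}
$\TE(\mathcal A_\eta)=2\log(1+\sqrt\eta)$.
\end{cor}

\begin{IEEEproof}
The two Kraus operators are orthogonal, so they give an eigenbasis of $J$. In this basis, the entries of $L_\sigma$ are $\tr[K_i^\dagger\sigma^{-1}K_j]$. For $\sigma=K_0/(1+\sqrt\eta)$,
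\[
L_\sigma=\diag\big((1+\sqrt\eta)^2,\ (1-\eta)(1+\sqrt\eta)\big).
\]
Hence $\Gamma\le\hI\le2\log(1+\sqrt\eta)$ for every input. For $\rho=|0\rangle\langle0|$, we have $\rho_E=\diag(1,0)$ and $\cM(\rho_EL_\sigma^{-1})=K_0K_0^\dagger/(1+\sqrt\eta)^2=\sigma^2$. Proposition~\ref{prop:closed} gives equality.
\end{IEEEproof}

At $\eta=1/2$, approximate synthesis costs $C_{\mathrm E}=1$ bit per use, while exact synthesis costs $1.543\ldots$ bits. The mutual information is at most twice the output entropy, so $C_{\mathrm E}(\mathcal A_\eta)=O(\eta\log\frac1\eta)$ as $\eta\to0$. The ratio of the two rates is therefore unbounded, even for qubit channels.

Next, let $\cN$ measure a classical symbol $x$ with distribution $p>0$ and prepare a pure state $|\psi_x\rangle$. Then $\rho_E=\diag(p)$ and $L_\sigma=\diag(\langle\psi_x|\sigma^{-1}|\psi_x\rangle)$ commute. By Proposition~\ref{prop:closed},
\begin{equation}
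\TE(\cN,p)=\min_\sigma\sum_xp(x)\log\langle\psi_x|\sigma^{-1}|\psi_x\rangle.\label{eq:pure}
\end{equation}

Finally, the analytic functions in \eqref{eq:Gamma} are needed even for a very simple channel.

\begin{prop}\label{prop:deph}
Let $\cN$ multiply the off-diagonal entries of a qubit state by $\gamma\in(0,1)$. Let $\rho=\diag(p_0,p_1)>0$ with $p_0\ne p_1$. Then $\hI(\cN^{\otimes2},\rho^{\otimes2})<2\hI(\cN,\rho)$, and
\[
I(\cN,\rho)<\Gamma(\cN,\rho)<\hI(\cN,\rho).
\]
\end{prop}

\section{Connection to Other Problems}

\begin{itemize}
\item Lossless Coding of Quantum Ensembles
\end{itemize}
Equation \eqref{eq:pure} is the optimal expected rate of classical communication for preparing the states of an ensemble remotely and without error. This is the zero-error, asymptotic form of the quantum Huffman coding problem of \cite{AGHY}. By Theorem~\ref{thm:equality}, the rate equals the von Neumann entropy of the average state precisely when every $|\psi_x\rangle$ is an eigenvector of that state. Thus, at zero error, the failure of the von Neumann entropy found in \cite{AGHY} persists under block coding.

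\begin{itemize}
\item No-Signalling Assistance
\end{itemize}
The fixed-length rate of Duan and Winter \cite{DuanWinter} is $\log\min\{\lambda:J\le\lambda I\otimes\sigma\text{ for some state }\sigma\}$. This equals $\inf_\sigma\log\|L_\sigma\|$, so it is at least $\TE(\cN)$. Hence entanglement alone attains their rate, or a smaller one, in expected length. Furthermore, our converse uses the shared resource only through the fact that it does not signal from the sender to the receiver. For variable-length codes, no-signalling correlations and entanglement therefore give the same rates.

\section{Concluding Remarks}

We characterized the communication needed to synthesize a quantum channel exactly with free entanglement. For one use, it is essentially the BS mutual information. For many uses, it is the single-letter quantity $\Gamma$. For full-rank inputs, $\Gamma$ exceeds the rate of approximate synthesis precisely when the joint state fails to commute with the product of its marginals.

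Two questions are left open. First, our code touches finitely many entangled pairs in almost every run, but their number is not bounded. We have not determined the rate when the shared state has finite dimension, nor the quantum analogue of the tradeoff in \cite{YuTanECS,YuDiscrete}. Second, we do not know whether the overhead in Theorem~\ref{thm:oneshot} can be made independent of the dimension, as it can classically.

\appendices

\section{Proof of Theorem \ref{thm:oneshot}}\label{app:oneshot}

We use the following fact throughout. For $T\ge0$ on $E$ and $\sigma>0$,
\begin{equation}
J^{1/2}TJ^{1/2}\le I\otimes\sigma\quad\Longleftrightarrow\quad T\le L_\sigma^{-1}.\label{eq:basic}
\end{equation}
Indeed, both sides say that $\|\sigma^{-1/2}J^{1/2}T^{1/2}\|\le1$.

\subsection{Converse Part}

Fix an exact code, and let $J_m$ be the Choi operator of $\cN_m$. Since $\sum_mJ_m=J$, we can write $J_m=J^{1/2}Q_mJ^{1/2}$, where $Q_m\ge0$ and $\sum_mQ_m=I_E$. The message $m$ has probability $\tr[\rho_EQ_m]$.

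Suppose that the receiver runs the decoder for $m$ regardless of the message actually sent. Its output is then an operator $\sigma_m\ge0$ with $\tr\sigma_m\le1$, independent of the input. This constant map is a sum of completely positive maps, one for each actual message, and one of them is $\cN_m$. Therefore $J_m\le I\otimes\sigma_m$.

Let $T:=\sum_m2^{-\ell_m}Q_m$, which is positive definite, and fix $\kappa\in(0,1)$. By Kraft's inequality, there is a state $\sigma>0$ with $\sigma\ge\kappa\sum_m2^{-\ell_m}\sigma_m$. Then $\kappa J^{1/2}TJ^{1/2}\le I\otimes\sigma$, and so $\kappa T\le L_\sigma^{-1}$ by \eqref{eq:basic}. The functions $\log x$ and $x^\theta$, $0<\theta<1$, are operator monotone and operator concave. The operator Jensen inequality gives
\begin{align}
\mathbb E_\rho[\ell]&\ge-\tr[\rho_E\log T]\ge\tr[\rho_E\log L_\sigma]+\log\kappa,\label{eq:conv}\\
\mathbb E_\rho[2^{-\theta\ell}]&\le\tr[\rho_ET^\theta]\le\kappa^{-\theta}\tr[\rho_EL_\sigma^{-\theta}].\label{eq:conv2}
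\end{align}
(If the lengths are unbounded, apply Jensen's inequality to $\min\{\ell_m,N\}$ and let $N\to\infty$.) Letting $\kappa\uparrow1$ in \eqref{eq:conv} proves $\ell^*\ge\hI$.

\subsection{Exact Removal of Entanglement}

The code will create a superposition of different amounts of entanglement, which must be removed without loss of coherence. Embezzling states \cite{vDH,LTW} do this approximately. With a stopping rule, it can be done exactly.

\begin{lem}\label{lem:erase}
Let $\phi_0,\dots,\phi_K$ be finite-dimensional bipartite unit vectors. Suppose that all their nonzero squared Schmidt coefficients lie in $\{c2^{-s}:s\in\mathbb Z\}$ for one constant $c>0$. Let $\chi$ be a bipartite vector with squared Schmidt coefficients $(\frac12,\frac14,\frac14)$. Two parties who share countably many copies of $\chi$ can implement
\[
\sum_k|\psi_k\rangle\otimes|k\rangle|k\rangle\otimes|\phi_k\rangle\ \longmapsto\ \sum_k|\psi_k\rangle\otimes|k\rangle|k\rangle
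\]
exactly and without communication, by a procedure that stops with probability one. Here each party holds one copy of $k$, and the vectors $\psi_k$ on the remaining systems are arbitrary.
\end{lem}

\begin{IEEEproof}
Let $n_k(s)$ be the multiplicity of $c2^{-s}$ among the squared Schmidt coefficients of $\phi_k\otimes\chi^{\otimes q}$. The distribution $s\mapsto n_k(s)c2^{-s}$ is the convolution of a fixed, finitely supported distribution with the law of $q+\mathrm{Bin}(q,\frac12)$. A fixed shift of this binomial law changes it by $o(1)$ in total variation as $q\to\infty$. Hence we may choose $q$ such that
\[
p:=\sum_sc2^{-s}\min_kn_k(s)\ge\tfrac12.
\]
For each $k$ and $s$, mark $\min_{k'}n_{k'}(s)$ of the Schmidt indices with coefficient $c2^{-s}$.

Controlled on its copy of $k$, each party measures whether its Schmidt index is marked. The two outcomes agree. The outcome ``marked'' has probability $p$ for every $k$, so the relative amplitudes of the different values of $k$ are unchanged by either outcome.

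After ``marked'', the normalized residual vectors have the same Schmidt coefficients for all $k$. Local isometries controlled on $k$ turn them into one fixed vector, which is discarded. After ``unmarked'', the normalized residual vectors satisfy the hypothesis of the lemma with $c/(1-p)$ in place of $c$. The parties then repeat the step with fresh copies of $\chi$. Each step is the last with probability at least $\frac12$.
\end{IEEEproof}

\subsection{Achievability Part}

Fix a state $\sigma>0$. We construct a code that satisfies \eqref{eq:ach}.

\emph{Step 1: Decomposition.} Let $K:=\lceil\log d_B\rceil$. Round each eigenvalue of $\sigma$ up to the nearest number $2^{-k}$ with $0\le k\le K$. This gives
\[
\sigma'=\sum_{k=0}^K2^{-k}P_k\ge\sigma,\qquad\tr\sigma'\le3,
\]
where the $P_k$ are orthogonal projections that sum to $I_B$. Let $L':=L_{\sigma'}$. Then $L'\le L_\sigma$ and $\|L'\|\le2^K\tr J\le2d^2$.

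Let $Q_0$ be the spectral projection of $L'$ for $(0,1]$, and let $Q_j$ be that for $(2^{j-1},2^j]$, where $1\le j\le j_{\max}:=\lceil\log(2d^2)\rceil$. Put $J_j:=J^{1/2}Q_jJ^{1/2}$, and let $\cN^{(j)}$ be the map with this Choi operator. Since $Q_j\le2^j(L')^{-1}$, \eqref{eq:basic} gives
\begin{equation}
\sum_j\cN^{(j)}=\cN,\qquad J_j\le2^jI\otimes\sigma'.\label{eq:pieces}
\end{equation}
Also by \eqref{eq:basic}, $\tr[\rho_EL_\sigma^{-1}]\le\tr[\rho^\top\otimes\sigma]=1$. Using the operator monotonicity and the concavity of the logarithm, we obtain
\begin{align}
\sum_jj\tr[\rho_EQ_j]&\le1+\tr[\rho_E\log(I+L_\sigma)]\nonumber\\
&=1+\tr[\rho_E\log L_\sigma]+\tr[\rho_E\log(I+L_\sigma^{-1})]\le2+\tr[\rho_E\log L_\sigma].\label{eq:meanj}
\end{align}

\emph{Step 2: Flattening.} Let $\widetilde B:=\bigoplus_k(P_kB)\otimes\mathbb C^{2^{K-k}}$. Its dimension is $D=2^K\tr\sigma'\le6d$. Let $\phi_k$ be a maximally entangled vector of Schmidt rank $2^{K-k}$, and define the isometry
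\[
F:|b\rangle\longmapsto\sum_kP_k|b\rangle\otimes|\phi_k\rangle\otimes|k\rangle.
\]
The vector $P_k|b\rangle$ and one half of $\phi_k$ form the system $\widetilde B$. The other half of $\phi_k$ and the register $|k\rangle$ form the environment. The resulting channel from $B$ to $\widetilde B$ maps $\sigma'$ to $2^{-K}I$. Apply it to $J_j$ and call the result $\widetilde J_j$. By \eqref{eq:pieces},
\begin{equation}
0\le D\widetilde J_j\le3\cdot2^jI,\qquad\sum_j\tr_{\widetilde B}\widetilde J_j=I_R.\label{eq:flat}
\end{equation}

\emph{Step 3: Covering.} Let $\epsilon:=1/\log d$ and $M:=\lceil9\epsilon^{-2}\ln(2d_AD)\rceil$. Draw independent Haar unitaries $U_{jm}$ on $\widetilde B$, for $0\le j\le j_{\max}$ and $1\le m\le2^jM$, and put
\[
Z:=\sum_{j,m}\frac{D}{2^jM}\,U_{jm}\widetilde J_jU_{jm}^\dagger.
\]
By \eqref{eq:flat}, $\mathbb EZ=I$ and each summand has norm at most $3/M$. We use the matrix Chernoff bound \cite[Theorem 1.1]{Tropp}: if independent positive semidefinite $N\times N$ matrices have norms at most $b$ and their sum has mean $I$, then, for $\epsilon\le1$, the norm of the sum exceeds $1+\epsilon$ with probability at most $Ne^{-\epsilon^2/(3b)}$. Here this probability is at most $\frac12$. Fix unitaries for which $Z\le(1+\epsilon)I$.

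Let $\Lambda_{jm}$ and $\Lambda_\perp$ be the completely positive maps from $A$ to $\widetilde B$ with Choi operators
\[
\frac{U_{jm}\widetilde J_jU_{jm}^\dagger}{(1+\epsilon)2^jM}\qquad\text{and}\qquad\frac1D\Big(I-\frac Z{1+\epsilon}\Big),
\]
respectively. They sum to the constant channel with output $I/D$. Moreover, $\tr_{\widetilde B}Z=DI_R$ for any choice of the unitaries. Hence $\Lambda_\perp$ is exactly $\frac\epsilon{1+\epsilon}$ times a trace-preserving map.

\emph{Step 4: The code.} Let $V_j$ be a Stinespring operator of $\cN^{(j)}$. Then
\[
W_{jm}:=\big((1+\epsilon)2^jM\big)^{-1/2}\,U_{jm}FV_j
\]
is a Stinespring operator of $\Lambda_{jm}$. Let $W_\perp$ be one of $\Lambda_\perp$, with an environment of dimension at most $d_AD$.

The parties share a maximally entangled vector $\Phi$ on $A'\widetilde B$, with $\widetilde B$ at the receiver. The map $\psi\mapsto\psi\otimes\Phi$ is a minimal dilation of the constant channel, and its environment $AA'$ is held by the sender. The map $\sum_a|a\rangle\otimes W_a$, where $a$ ranges over $\perp$ and the pairs $(j,m)$, is another dilation of that channel. The two therefore differ by an isometry on $AA'$. The sender applies this isometry and measures $a$. On outcome $a$, the operator $W_a$ has acted on the input, and the sender holds its whole environment.

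If $a=(j,m)$, the sender transmits $(j,m)$ and the receiver undoes $U_{jm}$. The parties then undo $F$, as follows. The receiver coherently copies $k$ from the direct sum $\widetilde B$. Lemma~\ref{lem:erase} removes $\phi_k$, and the receiver erases its copy of $k$ using the projections $P_k$. The sender measures its register $|k\rangle$ in the Fourier basis and transmits the outcome. The receiver corrects the phases, again using the $P_k$. None of the sender's operations depends on the receiver, so all of this needs only one message. Summed over $j$ and $m$, these runs implement $\frac1{1+\epsilon}\cN$.

If $a=\perp$, the sender teleports the environment of $W_\perp$, using at most $\lceil2\log(d_AD)\rceil$ bits. Since $W_\perp$ is proportional to an isometry, the receiver can invert it and apply $\cN$. These runs implement $\frac\epsilon{1+\epsilon}\cN$. Thus the code is exact.

Use one bit to distinguish the two cases, and fixed-length fields for $j$, for $m$ given $j$, and for the Fourier outcome. The value $j$ occurs with probability at most $\tr[\rho_EQ_j]$. Hence
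\[
\mathbb E_\rho[\ell]\le\sum_jj\tr[\rho_EQ_j]+1+\lceil\log(j_{\max}+1)\rceil+\lceil\log M\rceil+\lceil\log(K+1)\rceil+\epsilon\lceil2\log(d_AD)\rceil.
\]
We have $j_{\max},K=O(\log d)$ and $M=O(\log^3d)$, and the last term is $O(1)$. Together with \eqref{eq:meanj}, this proves \eqref{eq:ach}.

\section{Proof of Theorem \ref{thm:single}}\label{app:single}

\subsection{Interpolation Norms}

For an operator $X$ on $E$, let $\nu_0(X):=\|X\|_2$ and
\begin{equation}
\nu_1(X):=\tr\sqrt{\cM(XX^\dagger)}=\inf_{\sigma>0,\ \tr\sigma=1}\|L_\sigma^{1/2}X\|_2.\label{eq:nu1}
\end{equation}
The equality follows from $\inf_\sigma\tr[\sigma^{-1}Y]=(\tr\sqrt Y)^2$. If the entries of $J^{1/2}X$ are rearranged into a matrix with rows indexed by $B$, then $\nu_1(X)$ is the trace norm of that matrix. In particular, $\nu_1$ is a norm.

For a norm $\nu$, write $\nu^*(Y):=\sup_{X\ne0}|\langle Y,X\rangle|/\nu(X)$. Then $\nu_0^*=\nu_0$. The Hahn--Banach theorem and the duality of the trace and operator norms give
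\begin{equation}
\nu_1^*(Y)^2=\min\big\{\|\tr_R[WW^\dagger]\|:\ W:E\to R\otimes B,\ \ J^{1/2}W=Y\big\}.\label{eq:dual1}
\end{equation}
For $0<\theta<1$, the complex interpolation norm is
\begin{equation}
\nu_\theta(X):=\inf_{f\in\cF:\,f(\theta)=X}\Big(\sup_t\nu_0(f(it))\Big)^{1-\theta}\Big(\sup_t\nu_1(f(1+it))\Big)^\theta.\label{eq:interp}
\end{equation}
Besides the three-lines theorem, we use two standard facts about it.\footnote{In \cite{BL}, the functions are required to vanish at infinity. Multiplying by $e^{\delta(z-\theta)^2}$ and letting $\delta\downarrow0$ shows that this makes no difference.}
\begin{itemize}
\item Duality \cite[Corollary 4.5.2]{BL}: the dual norm $\nu_\theta^*$ is given by \eqref{eq:interp} with $\nu_0^*,\nu_1^*$ in place of $\nu_0,\nu_1$.
\item The Poisson inequality \cite[Lemma 4.3.2]{BL}: for $g\in\cF$,
\begin{equation}
\ln\nu_\theta^*(g(\theta))\le\sum_{j=0}^1\int_{\mathbb R}\ln\nu_j^*(g(j+it))\,\mu_j(t)\,\mathrm dt,\qquad
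\mu_j(t):=\frac{\sin\pi\theta}{2(\cosh\pi t-(-1)^j\cos\pi\theta)}.\label{eq:poisson}
\end{equation}
Here $\mu_0$ and $\mu_1$ are the densities of the harmonic measure of the strip at $\theta$. Their masses are $1-\theta$ and $\theta$.
\end{itemize}

Let $v:=\sqrt{\rho_E}$, so that $\|v\|_2=1$, and define
\[
\Gamma_\theta:=\frac2\theta\log\nu_\theta(v),\qquad\Gamma_{-\theta}:=-\frac2\theta\log\nu_\theta^*(v).
\]
Multiplying $f$ by $a^{z-\theta}$, $a>0$, leaves the product in \eqref{eq:interp} unchanged. We may thus normalize the first supremum to $1$. Comparison with \eqref{eq:Gamma} gives
\begin{equation}
\Gamma=\inf_{0<\theta<1}\Gamma_\theta.\label{eq:inf}
\end{equation}

\subsection{Single-letterization}

Let $c_n:=(n+1)^{d^2}$. Every permutation-invariant state on $B^{\otimes n}$ is at most $c_n\omega_n$, and the analogous statement holds on $A^{\otimes n}$ \cite{CKR}. Below, $L_\tau$ is formed from the channel $\cN^{\otimes n}$ when $\tau$ is a state on $B^{\otimes n}$.

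\begin{lem}\label{lem:tensor}
For all $n$, all $\theta\in(0,1)$, and all states $\tau>0$ on $B^{\otimes n}$,
\begin{equation}
\tr[\rho_E^{\otimes n}L_{\omega_n}^\theta]\le c_n^\theta\,2^{n\theta\Gamma_\theta},\qquad
\tr[\rho_E^{\otimes n}L_\tau^{-\theta}]\le2^{-n\theta\Gamma_{-\theta}}.\label{eq:tensor}
\end{equation}
\end{lem}

\begin{IEEEproof}
For every state $\sigma>0$, the bound $\sigma^{\otimes n}\le c_n\omega_n$ implies $L_{\omega_n}\le c_nL_\sigma^{\otimes n}$. By \eqref{eq:nu1},
\[
\|L_{\omega_n}^{1/2}X^{\otimes n}\|_2^2\le c_n\,\nu_1(X)^{2n}\quad\text{for every }X.
\]
Take $f\in\cF$ with $f(\theta)=v$. The three-lines theorem, applied to $z\mapsto L_{\omega_n}^{z/2}f(z)^{\otimes n}$, yields
\[
\|L_{\omega_n}^{\theta/2}v^{\otimes n}\|_2^2\le\Big(\sup_t\nu_0(f(it))^{2n}\Big)^{1-\theta}\Big(c_n\sup_t\nu_1(f(1+it))^{2n}\Big)^\theta.
\]
Taking the infimum over $f$ proves the first inequality.

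For the second, let $Y=J^{1/2}W$ with $W$ optimal in \eqref{eq:dual1}. By \eqref{eq:basic}, applied to $\cN^{\otimes n}$ with $T=L_\tau^{-1}$,
\[
\|L_\tau^{-1/2}Y^{\otimes n}\|_2^2\le\tr\big[(I\otimes\tau)(WW^\dagger)^{\otimes n}\big]\le\|\tr_R[WW^\dagger]\|^n=\nu_1^*(Y)^{2n}.
\]
Now apply the three-lines theorem to $z\mapsto L_\tau^{-z/2}g(z)^{\otimes n}$, where $g\in\cF$ and $g(\theta)=v$. Taking the infimum over $g$ and using duality, we get $\|L_\tau^{-\theta/2}v^{\otimes n}\|_2^2\le\nu_\theta^*(v)^{2n}$.
\end{IEEEproof}

\subsection{Matching the Two Bounds}

Choose $a,b>0$ such that $a\nu_0\le\nu_1\le b\nu_0$, and let $c:=b/a$. This constant depends only on $\cN$.

\begin{lem}\label{lem:gap}
Let $\|u\|_2=\|u'\|_2=1$ and $|\langle u,u'\rangle|=\cos\alpha$, where $0\le\alpha\le\pi/2$. Then
\begin{equation}
\nu_\theta(u')\le e^{c\alpha\theta}\nu_\theta(u),\qquad\nu_\theta^*(u')\le e^{c\alpha\theta}\nu_\theta^*(u).\label{eq:lip}
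\end{equation}
Consequently, $0\le\Gamma_\theta-\Gamma_{-\theta}\le c^2\theta\log e$.
\end{lem}

\begin{IEEEproof}
After changing the phase of $u'$, there is a plane rotation $\mathcal U$ of the Hilbert space of operators on $E$ with $\mathcal Uu=u'$ and $\|\mathcal U-\mathrm{id}\|\le\alpha$. This complex-linear map preserves $\nu_0$, and
\[
\nu_1(\mathcal UX)\le\nu_1(X)+b\alpha\,\nu_0(X)\le e^{c\alpha}\nu_1(X).
\]
Replacing $f$ with $\mathcal Uf$ in \eqref{eq:interp} proves the first part of \eqref{eq:lip}. The second follows in the same way, since $b^{-1}\nu_0\le\nu_1^*\le a^{-1}\nu_0$. Finally,
\[
1\le\nu_\theta(v)\,\nu_\theta^*(v)=\max_{\|u\|_2=1}|\langle v,u\rangle|\frac{\nu_\theta(v)}{\nu_\theta(u)}
\le\max_{0\le\alpha\le\pi/2}e^{c\alpha\theta}\cos\alpha\le e^{c^2\theta^2/2},
\]
where the last step uses $\cos\alpha\le e^{-\alpha^2/2}$. Taking $\frac2\theta\log$ completes the proof.
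\end{IEEEproof}

\subsection{Completion of the Proof}

By Jensen's inequality and Lemma~\ref{lem:tensor}, for all $\theta,\theta'\in(0,1)$,
\[
n\Gamma_{-\theta}\le\hI(\cN^{\otimes n},\rho^{\otimes n})\le\tr[\rho_E^{\otimes n}\log L_{\omega_n}]\le n\Gamma_{\theta'}+\log c_n.
\]
Letting $n\to\infty$ and using \eqref{eq:inf}, we obtain $\Gamma_{-\theta}\le\Gamma\le\Gamma_\theta$. Lemma~\ref{lem:gap} then shows that
\begin{equation}
\Gamma_{\pm\theta}\to\Gamma\quad\text{as }\theta\downarrow0,\text{ uniformly in }\rho.\label{eq:limit}
\end{equation}
In particular, $\Gamma$ is continuous in $\rho$, and \eqref{eq:sandwich} holds. Together with Theorem~\ref{thm:oneshot}, this proves Statement 1) and $\TE(\cN,\rho)=\Gamma(\cN,\rho)$.

For worst-case inputs, $\TE(\cN)\ge\max_\rho\Gamma(\cN,\rho)$ is now clear. For the reverse inequality, use the code of \eqref{eq:ach} for $\cN^{\otimes n}$ with $\sigma=\omega_n$. For a state $\zeta$ on $A^{\otimes n}$, the quantity $\tr[\zeta_EL_{\omega_n}^\theta]$ is a positive, linear, permutation-invariant functional of $\zeta$. We may therefore symmetrize $\zeta$ and bound it by $c_n\int\rho^{\otimes n}\,\mathrm d\rho$. By Jensen's inequality and Lemma~\ref{lem:tensor},
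\[
\tr[\zeta_E\log L_{\omega_n}]\le\frac1\theta\log\tr[\zeta_EL_{\omega_n}^\theta]\le n\max_\rho\Gamma_\theta+\Big(1+\frac1\theta\Big)\log c_n.
\]
Divide by $n$, let $n\to\infty$, and then let $\theta\downarrow0$ using \eqref{eq:limit}.

For Statement 2), choose $\theta$ with $\Gamma_{-\theta}>r$. Markov's inequality, \eqref{eq:conv2} with $\kappa\uparrow1$, and \eqref{eq:tensor} give
\[
\mathbb P(\ell\le nr)\le2^{n\theta r}\,\mathbb E[2^{-\theta\ell}]\le2^{-n\theta(\Gamma_{-\theta}-r)}.
\]

For Statement 3), note that $\nu_0$ and $\nu_1$ are multiplicative on tensor products of operators, and that $\nu_1^*$ is submultiplicative by \eqref{eq:dual1}. Taking tensor products of analytic functions shows that $\Gamma_\theta$ is subadditive and $\Gamma_{-\theta}$ is superadditive. By \eqref{eq:limit}, $\Gamma$ is additive. Hence $\TE(\cN)$ is superadditive. It is also subadditive, because codes can be run in parallel.

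\section{Proofs of Theorem \ref{thm:equality} and Corollary \ref{cor:cap}}\label{app:equality}

In this appendix and the next, all information quantities are measured in nats. We first record a way to bound $\Gamma$ from below.

\begin{lem}\label{lem:cert}
If $g\in\cF$ and $g(0)=v$, then
\begin{equation}
\Gamma\ge\limsup_{\theta\downarrow0}\frac1\theta\Big[\ln\|g(\theta)\|_2^2-\int\ln\|g(it)\|_2^2\,\mu_0(t)\,\mathrm dt-\int\ln\nu_1^*(g(1+it))^2\,\mu_1(t)\,\mathrm dt\Big].
\end{equation}
\end{lem}

\begin{IEEEproof}
The angle between $g(\theta)$ and $v$ tends to zero. By \eqref{eq:lip},
\[
\ln\nu_\theta^*(v)\le\ln\nu_\theta^*(g(\theta))-\ln\|g(\theta)\|_2+o(\theta).
\]
Now apply \eqref{eq:poisson} and $\Gamma\ge\Gamma_{-\theta}$.
\end{IEEEproof}

From the formula for $\mu_j$, as $\theta\downarrow0$,
\begin{equation}
\int t^2\mu_0(t)\,\mathrm dt=O(\theta),\qquad\frac{\mu_1(t)}\theta\to\beta(t):=\frac\pi{2(\cosh\pi t+1)}\ \text{ in }L^1.\label{eq:beta}
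\end{equation}
The function $\beta$ is a strictly positive probability density.

\subsection{Proof of Theorem \ref{thm:equality}}

Let $S:=\xi_R\otimes\xi_B$, which is positive definite. If $[\xi,S]=0$, then \eqref{eq:BS2} with $\sigma=\xi_B$ equals $D(\xi\|S)$. Hence $\Gamma\le\hI\le I(\cN,\rho)$. It remains to prove that $\Gamma\ge I(\cN,\rho)$ always, with strict inequality if $[\xi,S]\ne0$.

\emph{The test function.} Define the positive map $\cT(X):=\tr_R[\xi_R^{1/2}X\xi_R^{1/2}]$. It commutes with left and right multiplication by operators on $B$. Define the entire functions
\begin{align*}
Z(z)&:=S^{-z/2}\xi S^{z/2-1}, & \Delta(z)&:=\xi-Z(z)S,\\
H_0(z)&:=z(2-z)e^{(z-1)^2}\Delta(2-\bar z)^\dagger, & H(z)&:=H_0(z)-I\otimes\cT\big(H_0(z)Z(z)\big).
\end{align*}
They are bounded on the strip, and $H(0)=0$. The powers of $\xi_R$ cancel under the partial trace in $\cT(Z(z))$. Therefore
\begin{equation}
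\cT(Z(z))=\xi_B^{-z/2}\,\xi_B\,\xi_B^{z/2-1}=I,\qquad\cT\big(H(z)Z(z)\big)=0.\label{eq:cancel}
\end{equation}
Let $\varphi(z):=\tr[\xi H(z)]$. Then $\varphi=\tr[\xi H_0]-\tr[SH_0Z]=\tr[H_0\Delta]$. On the right edge of the strip, $2-\bar z=z$, so
\begin{equation}
\varphi(1+it)=(1+t^2)e^{-t^2}\|\Delta(1+it)\|_2^2\ge0.\label{eq:phi}
\end{equation}
For $\epsilon\in[0,1]$, with $U$ as in \eqref{eq:polar}, set
\[
G(z):=(I+\epsilon H(z))S^{-z/2}\xi^{z/2},\qquad g(z):=U^\dagger\xi^{1/2}G(z)U=J^{1/2}\xi_R^{1/2}G(z)U.
\]
Then $g\in\cF$, $g(0)=v$, and $\|g(z)\|_2=\|\xi^{1/2}G(z)\|_2$.

\emph{The three terms.} In the following, $C$ denotes constants independent of $\epsilon$, $\theta$, and $t$. Differentiating at $z=0$ gives
\begin{equation}
\ln\|g(\theta)\|_2^2=\theta D(\xi\|S)+2\epsilon\re\varphi(\theta)+O(\theta^2).\label{eq:t1}
\end{equation}
On the left edge, $S^{-it/2}\xi^{it/2}$ is a contraction and $\|H(it)\|\le C|t|$. Hence
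\begin{equation}
\ln\|g(it)\|_2^2\le\ln\|\xi^{1/2}(I+\epsilon H(it))\|_2^2\le2\epsilon\re\varphi(it)+C\epsilon^2t^2.\label{eq:t2}
\end{equation}
On the right edge, $Z$ is Hermitian and $GG^\dagger=(I+\epsilon H)Z(I+\epsilon H)^\dagger$. Use $W=\xi_R^{1/2}GU$ in \eqref{eq:dual1}. By \eqref{eq:cancel}, the terms linear in $\epsilon$ vanish, and
\begin{equation}
\ln\nu_1^*(g(1+it))^2\le\ln\|\cT(GG^\dagger)\|=\ln\|I+\epsilon^2\cT(HZH^\dagger)\|\le C\epsilon^2.\label{eq:t3}
\end{equation}

\emph{Conclusion.} Since $\re\varphi$ is bounded and harmonic,
\[
\re\varphi(\theta)-\int\re\varphi(it)\,\mu_0(t)\,\mathrm dt=\int\varphi(1+it)\,\mu_1(t)\,\mathrm dt.
\]
Substituting \eqref{eq:t1}--\eqref{eq:t3} into Lemma~\ref{lem:cert} and using \eqref{eq:beta}, we obtain
\[
\Gamma\ge I(\cN,\rho)+2\epsilon\int\varphi(1+it)\beta(t)\,\mathrm dt-C\epsilon^2.
\]
The choice $\epsilon=0$ gives $\Gamma\ge I(\cN,\rho)$. If $[\xi,S]\ne0$, then $\Delta(1)=\xi-S^{-1/2}\xi S^{1/2}\ne0$. The integral is then positive by \eqref{eq:phi}, and a small $\epsilon>0$ gives strict inequality.

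\subsection{Proof of Corollary \ref{cor:cap}}

If \eqref{eq:commute} fails, then $\TE(\cN)\ge\Gamma(\cN,\rho)>C_{\mathrm E}(\cN)$. Suppose that it holds. Let $\sigma:=\cN(\rho)$, and consider the linear functional $h(\zeta):=\tr[\zeta_E\ln L_\sigma]$. For all states $\zeta>0$,
\[
h(\zeta)\ge\Gamma(\cN,\zeta)\ge I(\cN,\zeta),
\]
with equality at $\zeta=\rho$. The function $I(\cN,\cdot)$ is differentiable on the positive definite states and is maximized at $\rho$, so its derivative vanishes there. The function $h-I(\cN,\cdot)$ is minimized at $\rho$, so the derivative of $h$ along the set of states vanishes as well. Thus $h$ equals $C_{\mathrm E}(\cN)$ on all states, and $\max_\zeta\Gamma(\cN,\zeta)=C_{\mathrm E}(\cN)$.

\section{Proofs of Propositions \ref{prop:closed} and \ref{prop:deph}}\label{app:examples}

We need the gradient of $L\mapsto\tr[\rho_E\ln L]$. It is (see \cite[Lemma 3.4]{SBT})
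\begin{equation}
\int_0^\infty(L+s)^{-1}\rho_E(L+s)^{-1}\,\mathrm ds=\int L^{-(1+it)/2}\rho_EL^{-(1-it)/2}\,\beta(t)\,\mathrm dt.\label{eq:grad}
\end{equation}

\subsection{Proof of Proposition \ref{prop:closed}}

Let $L:=L_\sigma$ and $g(z):=L^{z/2}v$. Then $\|g(it)\|_2=1$. Moreover, $g(1+it)=J^{1/2}W$ with $W=\sigma^{-1}J^{1/2}L^{(-1+it)/2}v$. By the two hypotheses,
\[
\tr_R[WW^\dagger]=\sigma^{-1}\cM(\rho_EL^{-1})\sigma^{-1}=I.
\]
Hence $\nu_1^*(g(1+it))\le1$. Lemma~\ref{lem:cert} gives
\[
\Gamma\ge\lim_{\theta\downarrow0}\frac1\theta\ln\tr[\rho_EL^\theta]=\tr[\rho_E\ln L]\ge\hI\ge\Gamma.
\]
If $\sigma$ is a minimizer and $[L,\rho_E]=0$, then \eqref{eq:grad} equals $\rho_EL^{-1}$. Stationarity in $\sigma$ then says that $\sigma^{-1}\cM(\rho_EL^{-1})\sigma^{-1}=\lambda I$ for some $\lambda$. Multiplying by $\sigma$ and taking the trace gives $\lambda=\tr\rho_E=1$.

\subsection{Proof of Proposition \ref{prop:deph}}

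We test whether the tensor square of an optimizer is stationary, in the spirit of the single-copy criterion of \cite{BRT}. Here $E$ is spanned by $|00\rangle$ and $|11\rangle$. The unit vectors $|e_x\rangle:=J^{1/2}|xx\rangle$, $x\in\{0,1\}$, have inner product $\gamma$, and
\[
\rho_E=\sum_xp_x|e_x\rangle\langle e_x|,\qquad L_\sigma=\sum_x(\sigma^{-1})_{xx}|e_x\rangle\langle e_x|.
\]
Since $(\sigma^{-1})_{xx}\ge1/\sigma_{xx}$, there is a diagonal minimizer $\sigma=\diag(s_0,s_1)$ in \eqref{eq:BS}. Let $L:=L_\sigma$ and
\[
a_x(t):=s_x^{-2}\langle e_x|L^{-(1+it)/2}\rho_EL^{-(1-it)/2}|e_x\rangle.
\]
Note that $\sum_xs_xa_x(t)=1$. By \eqref{eq:grad}, stationarity of $\sigma$ gives $\int a_x\beta=1$ for both $x$.

Suppose that $\hI(\cN^{\otimes2},\rho^{\otimes2})=2\hI(\cN,\rho)$. Then $\sigma\otimes\sigma$ is a minimizer for two copies, and the same computation gives $\int a_xa_{x'}\beta=1$ for all $x,x'$. Thus $a_x$ has variance zero under $\beta$, so $a_x\equiv1$.

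Because $0<\gamma<1$, the vector $e_0$ is not an eigenvector of $L$. In particular, $L$ has distinct eigenvalues. Expanding in an eigenbasis of $L$, we see that $a_0$ can be constant only if $\rho_E$ is diagonal in that basis. Hence
\[
0=[L,\rho_E]=\Big(\frac{p_1}{s_0}-\frac{p_0}{s_1}\Big)\big[\,|e_0\rangle\langle e_0|,\ |e_1\rangle\langle e_1|\,\big].
\]
The last commutator is nonzero, so $\rho_E=\lambda L$ with $\lambda=p_0s_0=p_1s_1$. Then $1=a_x=\lambda s_x^{-2}$ for both $x$. This forces $s_0=s_1$ and $p_0=p_1$, a contradiction.

Therefore $\hI$ is strictly subadditive here, and \eqref{eq:sandwich} with $n=2$ gives $\Gamma<\hI$. Finally, $\xi_R\otimes\xi_B$ acts on $E$ as $\diag(p_0^2,p_1^2)$, whereas $\xi$ has the off-diagonal entry $\gamma\sqrt{p_0p_1}\ne0$. The two do not commute, so $I(\cN,\rho)<\Gamma$ by Theorem~\ref{thm:equality}.

\end{document}
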